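# Sublinear extension complexity in every fixed dimension via induced points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every fixed $d$ there is $c_d>0$ such that each $d$-dimensional polytope with $n$ vertices is a projection of a polytope with $\mathcal O(n^{1-c_d})$ facets. Equivalently, a nonnegative matrix of bounded rank with $n$ columns has nonnegative rank $\mathcal O(n^{1-c})$. To our knowledge, no $o(n)$ bound was previously available in any dimension $d\ge3$. The proof routes the matrix in two steps through a small set of induced points. It then repairs the entries that this routing cannot represent, using intermediate states shared by many columns.

## 1 Introduction

Large Markov kernels are often compressed by splitting one step into two: the chain first jumps to one of a few intermediate states and then jumps back. Linear algebra alone does not determine how many such states are needed. For example, take distinct real numbers $t_1,\ldots,t_n$ and normalize the rows of the matrix $\{(t_i-t_j)^2\}$. The resulting transition matrix has rank three. However, every column has a different zero pattern, so an exact two-step representation needs at least $\log_2 n$ states. The smallest possible number of states is the nonnegative rank (Cohen and Rothblum, 1993).

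The same quantity measures the size of linear programs. The extension complexity $\operatorname{xc}(P)$ of a polytope $P$ is the least number of facets of a polytope that projects onto $P$. Yannakakis (1991) showed that it equals the nonnegative rank of the slack matrix of $P$, whose ordinary rank is $\dim P+1$. A polytope with $n$ vertices is a projection of a simplex, so $\operatorname{xc}(P)\le n$. We study whether this trivial bound can be essentially tight when the dimension is fixed.

Most earlier work concerns polygons. Beasley and Laffey (2009) asked whether matrices of rank three and arbitrary size can have full nonnegative rank. Shitov (2014a) and Padrol and Pfeifle (2015) gave a negative answer, with a bound of about $6n/7$. Shitov (2014b) then proved that every $n$-gon has extension complexity $\mathcal O(n^{2/3})$. In the other direction, Fiorini et al. (2012) proved that generic $n$-gons need at least $\sqrt{2n}$ facets.

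In higher dimensions, the sublinear bounds known to us require special structure. Bogomolov et al. (2015) obtain a polylogarithmic bound for cyclic polytopes with consecutive integer parameters. The closest work is Kwan et al. (2022), which investigates the extension complexity of low-dimensional polytopes. They show that random polytopes of fixed dimension typically have extension complexity of order $\sqrt n$. They also construct polytopes of dimension $n^{o(1)}$ with at most $n$ vertices and extension complexity $n^{1-o(1)}$. These results leave open whether nearly linear extension complexity already occurs in some fixed dimension.

In this article, we show that it does not. Every $d$-dimensional polytope with $n$ vertices, or with $n$ facets, satisfies
$$\operatorname{xc}(P)=\mathcal O_d(n^{1-c_d}),\qquad c_d=2^{-\mathcal O(d^2\log d)}.$$
No assumption is made on the distribution, separation or bit length of the vertices. The exponent is not claimed to be sharp, and for $d=2$ it is weaker than that of Shitov (2014b).

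Our starting point is the transition decomposition of He et al. (2024). They approximate a random walk on a point cloud by a two-step walk through induced points. In one version, following Liu et al. (2010), each data point is represented by a convex combination of a few nearby induced points. We apply this decomposition to the vertices of a polytope. It reproduces every affine function exactly, but a facet inequality may be negative at an induced point, and then the factorization is not nonnegative. We repair these entries with additional states, each shared by polynomially many vertices from different clusters.

Sharing one factor among rescaled columns from separated clusters is an idea from Shitov (2014b) and Kwan et al. (2022). The strategy of repeatedly extracting a structured subset of vertices is also due to Shitov. Our rapidly increasing sequences resemble those of Bukh et al. (2017). The new ingredient is a dichotomy that holds for arbitrary point sets. On each cluster, a facet inequality is either nearly proportional to one of at most $d+1$ fixed functions, or it is small enough to be carried by a shared state. We prove this by Gaussian elimination along a hierarchy of bounded depth.

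Section 2 collects the standard tools. Section 3 describes the factorization, and Section 4 states the results that justify it. Section 5 gives two applications, and Section 6 discusses what remains open. All remaining proofs are in Section 7.

## 2 Preliminary

Throughout, $d\ge2$ is fixed and $r=d+1$. A *form* is an affine function on $\mathbb R^d$, so the forms make up an $r$-dimensional vector space. Implicit constants depend only on $d$.

### 2.1 Nonnegative rank and extension complexity

The nonnegative rank $\operatorname{rank}_+M$ is the least number of nonnegative rank-one matrices with sum $M$. It is subadditive, it is invariant under transposition and positive scaling of columns, and it is at most the number of columns. For a finite family $F$ of forms and a finite point set $V$, write $M(F,V)=\{f(v)\}_{f\in F,\,v\in V}$. We use three further facts.

**(N1)** If $P$ is full-dimensional with vertex set $V$ and facet inequalities $\{f\ge0\}_{f\in F}$, then $\operatorname{xc}(P)=\operatorname{rank}_+M(F,V)$ (Yannakakis, 1991).

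**(N2)** Every form that is nonnegative on such a polytope is a nonnegative combination of its facet forms. This is Farkas' lemma.

**(N3)** Among matrices of a given size, those with $\operatorname{rank}_+\le k$ form a closed set. Indeed, scale the two factors of each rank-one term to have the same largest entry. Along a convergent sequence of matrices, all factors are then bounded.

### 2.2 Tools from discrete geometry

**(G1)** A real sequence of length $\ell$ has a monotone subsequence of length at least $\sqrt\ell$ (Erdős and Szekeres, 1935).

**(G2)** Any $H\ge1$ forms take $\mathcal O(H^d)$ joint sign patterns on $\mathbb R^d$.

**(G3)** For a finite $X\subset\mathbb R^d$ and $0<\varepsilon\le1/2$, there is an *$\varepsilon$-net* $Y\subset X$ of size $\mathcal O(\varepsilon^{-1}\log\varepsilon^{-1})$. This means that any form nonnegative on $Y$ is negative at fewer than $\varepsilon|X|$ points of $X$ (Haussler and Welzl, 1987).

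**(G4)** For $2\le K<|X|$, the set $X$ can be partitioned into classes of between $K$ and $2K-1$ points, each lying in a relatively open simplex. Every hyperplane meets, without containing, only $\mathcal O\{(|X|/K)^{1-1/d}\}$ of these simplices (Matoušek, 1992).

In (G4), intersect the closure of each simplex with a cube containing $X$, and call the $\mathcal O(1)$ vertices of the result the *anchors* of the class. Every point of a class is a convex combination of its anchors. For each form, all but $\mathcal O\{(|X|/K)^{1-1/d}\}$ classes have the following property: the form is either nonnegative at all anchors of the class or negative at all points of the class.

## 3 Methodology

We construct a subset $S'$ of the points on which the nonnegative rank is much smaller than $|S'|$. The main theorem will follow by removing such subsets repeatedly. Set
$$T=(2r)^r,\qquad \gamma=d(2^r+4d+5),\qquad \theta=\frac1{2(\gamma+2)T+4d+6}.$$

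**Assumption 1.** The set $V\subset\mathbb R^d$ has $n\ge n_0(d)$ points, and no $d+1$ of them lie on a hyperplane.

The parameter $m$ defined below is at least a fixed power of $n$. We take $n_0(d)$ large enough that each of the finitely many quantities of size $\mathcal O(\log m)$ in the proofs is at most $\sqrt m$.

### 3.1 Selection of induced points

**Step 1, extract a chain.** A *$\kappa$-chain* is an ordered set of points together with forms $z_1,\ldots,z_\kappa$ that are positive on it, such that each ratio $z_{a+1}/z_a$ at least doubles from one point to the next. Any ordering of $V$ is a $1$-chain with $z_1=1$.

Let $\kappa\le r$ be the largest integer for which $V$ contains a $\kappa$-chain with $N=\lceil n^{\theta^{\kappa-1}}\rceil$ points. Fix such a chain $S$, and put
$$m=\lceil N^\theta\rceil\ge n^{\theta^r},\qquad \delta=m^{-2}.$$
All subsets of $S$ inherit its order.

A *window* of a form $x$ is a set
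$$\{v\in S:\ x(v)/z_a(v)\in\lambda\,[1,1+\delta]\},\qquad\lambda\ne0.$$
If a set $G$ lies in such a window, we say that $x$ has *class $a$* on $G$. The class is unique when $|G|\ge2$, because $(1+\delta)^2<2$.

**Proposition 1.** For every form $x$, the points of $S$ where $x\ne0$ are covered by at most $m^{2^r+3}$ windows of $x$.

Thus, although the coordinates may span arbitrarily many scales, every form has few scales relative to $z_1,\ldots,z_\kappa$.

**Step 2, build a hierarchy.** Define
$$K=m^2,\quad q=m^{2d},\quad B=m^\gamma,\quad N_T=2qK,\quad N_s=4mB\,N_{s+1}\quad(0\le s<T).$$
We build a tree of depth $T$. A node of depth $s$ is a set $G\subset S$ of $N_s$ points, together with a finite set $\Gamma(G)$ of forms, each of which has a class on $G$. The root $G_0$ consists of the first $N_0$ points of $S$, and $\Gamma(G_0)=\{z_1\}$. A node $G$ of depth $s<T$ is processed as follows.

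1. Cut $G$ into $2m$ consecutive segments of equal size. The odd-numbered segments are its *blocks* $I_1,\ldots,I_m$. In the segment between $I_j$ and $I_{j+1}$, choose a *marker* $u_j$ at least $K$ places away from both blocks.
2. Choose an $m^{-2}$-net $Y_i\subset I_i$ of size at most $m^3$ in each block. We call these the *net points* of $G$.
3. Extend $\Gamma(G)$ to a set $\Gamma^+$. For each set of at most $d$ net points of $G$ and its ancestors, add one nonzero form vanishing on that set, unless one is already present.
4. In each block, choose $B$ disjoint children of size $N_{s+1}$, on each of which every form in $\Gamma^+$ has a class. Each child receives the set $\Gamma^+$.

**Step 3, attach local anchors.** Apply (G4) to each leaf, with class size $K$. Keep $q$ of the classes and trim each to exactly $K$ points. These sets are the *clusters*, and $S'$ is their union. Their anchors are the induced points. For $v$ in a cluster $C$, fix a representation
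$$v=\sum_g Z_{vg}\,g,\qquad Z_{vg}\ge0,\qquad\sum_gZ_{vg}=1, \tag{1}$$
where $g$ runs over the anchors of $C$. The matrix $Z$ is a sparse transition matrix from $S'$ to the induced points.

**Proposition 2.** Steps 2 and 3 can be carried out. Every block $I_i$ of a node of depth $s$ contains the same number $q_s$ of clusters, and $q_sK\ge4^{-T}|I_i|$.

Let $F_0$ be the set of facet forms of $\operatorname{conv}(G_0)$. We call its members *rows*. There are at most $N_0^d$ rows, and all are nonnegative on $G_0$.

### 3.2 Shared intermediate states

Equation (1) gives $f(v)=\sum_gZ_{vg}f(g)$. This is a nonnegative factorization wherever $f$ is nonnegative at the anchors. The next two steps prepare for the other case.

**Step 4, form teams and threads.** In a *round*, at every node of depth $s<T$, we split the clusters contained in the node into $q_s$ *teams*. Each team $(C_1,\ldots,C_m)$ has one cluster $C_i\subset I_i$ from every block. We use $L=\mathcal O(\log m)$ rounds, chosen in Lemma 4.

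Number the points of each cluster from $1$ to $K$. The points of a team that carry the same number form a *thread* $(w_1,\ldots,w_m)$. For a thread and a pair $1\le a\le b\le\kappa$, put $R=z_b/z_a$ and define positive weights by
$$\beta_1=1,\qquad \beta_{j+1}=\beta_j\frac{R(u_j)}{R(w_{j+1})},\qquad \alpha_j=\frac{\beta_j}{z_a(w_j)}. \tag{2}$$
The weights do not depend on any row.

**Step 5, test each row on each cluster.** Fix a row $f$ and a cluster $C$, and set
$$D_a=\max_{w\in C}\frac{f(w)}{z_a(w)},\qquad 1\le a\le\kappa.$$
These numbers are positive because $K>d$. We say that $C$ is *anchored* for $f$ if $f\ge0$ at all anchors of $C$. We say that $C$ is *flat* for $f$, with index $e$, if
$$(1-1/r)\,D_ez_e\le f\le D_ez_e\quad\text{on }C. \tag{3}$$

For $s<T$, consider the node of depth $s$ that contains $C$, and let $I_j$ be its block containing $C$. For $a\le b$ and $R=z_b/z_a$, define the *ceilings*
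$$\varphi_i=\begin{cases}D_b\,R(u_{j-1})\,z_a,&i<j,\\[2pt] D_a\,R(u_j)^{-1}z_b,&i>j.\end{cases} \tag{4}$$
The pair $(f,C)$ *passes the test $(s,a,b)$* if
$$f(y)\ge m\,\varphi_i(y)\qquad\text{for all }i\ne j\text{ and }y\in Y_i.$$
A cluster in $I_i$, $i\ne j$, is *safe* for this pair and test if both $f\ge0$ and $f\ge m\varphi_i$ hold at all its anchors. In particular, a safe cluster is anchored for $f$.

### 3.3 The factorization

Each row $f$ treats each cluster $C$ in exactly one of three ways.

- If $C$ is anchored for $f$, the row uses the anchors.
- If $C$ is flat but not anchored, the row fixes an index $e$ satisfying (3).
- Otherwise, the row gives $C$ one *label* $(s,a,b,\ell)$. We require that $(f,C)$ passes the test $(s,a,b)$, and that all teammates of $C$ at depth $s$ in round $\ell$ are safe.

Theorem 1 and Lemma 4 show that such a label exists. A labelled cluster is not anchored, whereas its teammates are. Hence a row gives the label $(s,a,b,\ell)$ to at most one cluster in any team of depth $s$ in round $\ell$.

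We write $M(F_0,S')$ as a sum of four kinds of matrices. All unspecified entries are zero.

**(i) Thread terms.** Take a label $(s,a,b,\ell)$ and a thread of depth $s$ in round $\ell$, with the weights (2). Put $h(f)=\alpha_jf(w_j)$ if $f$ gives this label to the cluster of $w_j$. Put $h(f)=0$ if there is no such $j$. The term has entry $h(f)/\alpha_i$ in row $f$ and column $w_i$.

**(ii) Correction blocks.** Take a label $(s,a,b,\ell)$, a team of depth $s$ in round $\ell$, and indices $i\ne j$. The block is supported on the rows that give this label to $C_j$ and on the columns in $C_i$. Its entry in column $w_i$ is
$$r\,\varphi_i(w_i)-\frac{\alpha_j}{\alpha_i}f(w_j). \tag{5}$$
Here $w_j$ and the weights belong to the thread of $w_i$, and $\varphi_i$ is the ceiling defined by $(f,C_j)$.

**(iii) Flat blocks.** Take a cluster $C$ and an index $e$. The block has entries $f(v)$, where $v\in C$ and $f$ runs over the rows that fixed the index $e$ for $C$.

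**(iv) Anchor terms.** Suppose $C$ is anchored for $f$. Consider the labels $(s,a,b,\ell)$ that $f$ gives to a teammate of $C$ at depth $s$ in round $\ell$. Each of them defines a ceiling on the block containing $C$. List these ceilings as $\psi_1,\ldots,\psi_k$, and set
$$f^C=f-r(\psi_1+\cdots+\psi_k). \tag{6}$$
For each anchor $g$ of $C$, the term has entry $f^C(g)Z_{vg}$ in every such row $f$ and every column $v\in C$.

The saving comes from (i), where a single rank-one term serves $m$ columns.

## 4 Theory

We first control the blocks of the factorization. We then show that labels always exist, and finally count the terms. Assumption 1 is in force up to and including Theorem 2.

### 4.1 Dominated blocks and thread weights

**Lemma 1.** Let $U$ be a real matrix of rank at most $r$, and suppose $|U_{ij}|\le\xi_i\eta_j$ for nonnegative vectors $\xi$ and $\eta$. Then $r\,\xi\eta^\top+U$ is nonnegative and has nonnegative rank at most $2r$.

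**Lemma 2.** Let $(w_1,\ldots,w_m)$ be a thread with the weights (2), and let $\varphi_i$ be the ceilings (4) defined by a row $f$ and the cluster of $w_j$. Then
$$0\le\frac{\alpha_j}{\alpha_i}f(w_j)\le\varphi_i(w_i)\qquad\text{for all }i\ne j.$$

A shared state must have the exact value $f(w_j)$ in column $w_j$, so it also contributes to the other columns of its thread. Lemma 2 bounds this contribution by a rank-one matrix. Lemma 1 then completes it to a multiple of that matrix with $2r$ further terms per block.

### 4.2 The dichotomy

**Lemma 3.** Suppose $(f,C)$ fails the test $(s,a,b)$. Let $G_s\supset G_{s+1}$ be the nodes of depths $s$ and $s+1$ that contain $C$. Then there are a net point $y$ of $G_s$ and an index $c\in\{a,b\}$ such that, for all $a\le e\le b$ and all $v\in G_{s+1}$,
$$z_e(y)\frac{z_c(v)}{z_c(y)}\le z_e(v),\qquad f(y)\frac{z_c(v)}{z_c(y)}\le\lambda\,D_ez_e(v). \tag{7}$$
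Here $\lambda=m^{-1}$ if $a<b$, and $\lambda=m$ if $a=b$.

A failed test therefore supplies a point at which $f$ is small. Using $r$ such points as pivots, we can reconstruct $f$ and control its variation on $C$.

**Theorem 1.** For every row $f$ and every cluster $C$, either $C$ is flat for $f$, or $(f,C)$ passes at least one test.

**Lemma 4.** One can choose $L=\mathcal O(\log m)$ rounds with the following property. Whenever a pair $(f,C)$ passes a test $(s,a,b)$, there is a round in which all teammates of $C$ at depth $s$ are safe.

**Remark 1.** There are at most $Tr^2$ tests, independently of $n$. The many forms in $\Gamma(G)$ determine the hierarchy, but they do not enter the weights (2). This is why each column belongs to only $\mathcal O(\log m)$ thread terms.

### 4.3 Nonnegative rank and extension complexity

**Theorem 2.** Under Assumption 1, the nonempty set $S'\subset V$ satisfies
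$$\operatorname{rank}_+M(F,S')\le|S'|\,n^{-\theta^r/2}$$
for every finite family $F$ of forms that are nonnegative on $V$.

We now state the main result.

**Theorem 3.** Let $d\ge2$ and $c_d=\theta^{d+1}/4$. There is a constant $A_d$ such that the following statements hold.

1. Every nonnegative matrix of rank at most $d+1$ with $n$ columns, or with $n$ rows, has nonnegative rank at most $A_d\,n^{1-c_d}$.
2. Every $d$-dimensional polytope with $n$ vertices, or with $n$ facets, has extension complexity at most $A_d\,n^{1-c_d}$.

**Remark 2.** Since $1/\theta=2^{\mathcal O(d\log d)}$, we have $c_d=2^{-\mathcal O(d^2\log d)}$. The other side of the matrix may be arbitrarily long. In particular, the theorem covers polytopes with $n$ vertices and on the order of $n^{\lfloor d/2\rfloor}$ facets.

## 5 Applications

### 5.1 Exact two-step random walks

The first application returns to the transition decomposition that motivated the construction.

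**Corollary 1.** Every $n\times n$ transition matrix $\Pi$ of rank at most $d+1$ factors exactly as $\Pi=Z_1Z_2$. Here $Z_1$ and $Z_2$ are row-stochastic matrices of sizes $n\times k$ and $k\times n$, with $k\le A_dn^{1-c_d}$.

Indeed, take a nonnegative factorization from Theorem 3 and delete the zero rows of its second factor. Normalize the remaining rows and absorb the constants into the first factor. Then $Z_1\mathbf 1=Z_1Z_2\mathbf 1=\Pi\mathbf 1=\mathbf 1$.

### 5.2 Polytopes with nearly linear extension complexity

**Corollary 2.** Suppose $P_n$ has at most $n$ vertices and $\operatorname{xc}(P_n)=n^{1-o(1)}$. Then $\dim P_n\to\infty$.

Otherwise the dimension would be constant along a subsequence, contradicting Theorem 3. Thus the dimension $n^{o(1)}$ in the construction of Kwan et al. (2022) cannot be replaced by a constant.

## 6 Conclusion

We have shown that bounded rank forces a polynomial saving in nonnegative rank, and hence that bounded dimension forces a polynomial saving in extension complexity. Local anchors provide an exact two-step representation wherever a row is nonnegative on them. Flat blocks and shared states account for all other entries.

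The optimal exponent remains undetermined. Pyramids over generic polygons give a lower bound of order $\sqrt n$ in every fixed dimension, and our upper bound is far from it. It is also open whether $c_d$ can be chosen independently of $d$. Finally, our argument is an existence proof, and we do not analyze the cost of finding the factorization.

## 7 Supplementary materials

### A. Proof of Proposition 1

We first show that an $(r+1)$-chain has $\mathcal O(1)$ points. Its forms satisfy a nontrivial relation $\sum_ac_az_a=0$. At each point of the chain, the largest of the numbers $|c_a|z_a$ is therefore at most $r$ times the second largest. For a fixed pair $a<b$ with nonzero coefficients, the ratio $|c_b|z_b/(|c_a|z_a)$ at least doubles at each step. It lies in $[1/r,r]$ at no more than $2\log_2r+1$ points. Summing over pairs proves the claim.

Since $m\ge n^{\theta^\kappa}$, it follows that $V$ contains no $(\kappa+1)$-chain with $m$ points. This is the claim just proved if $\kappa=r$, and the maximality of $\kappa$ otherwise.

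Fix a form $x$. Choose an inclusion-maximal set $X\subset\{v\in S:x(v)\ne0\}$ such that, for every $a$, the values of $|x|/z_a$ at any two distinct points of $X$ differ by a factor of at least two.

Suppose $|X|\ge2m^{2^\kappa}$. Keep at least half of $X$ on which $x$ has constant sign, and apply (G1) once for each $a$. We obtain $m$ points, in the order of $S$, along which each $|x|/z_a$ either at least doubles at every step or at least halves at every step. If it increases for some index, it also increases for all smaller indices. So it increases exactly for $a\le a_0$, for some $0\le a_0\le\kappa$. The forms
$$z_1,\ldots,z_{a_0},\ \pm x,\ z_{a_0+1},\ldots,z_\kappa$$
then make these points a $(\kappa+1)$-chain, which is impossible. Hence $|X|<2m^{2^r}$.

By maximality of $X$, every $v\in S$ with $x(v)\ne0$ has $|x(v)|/z_a(v)$ within a factor of two of $|x(p)|/z_a(p)$, for some $a$ and some $p\in X$. For each pair $(a,p)$, at most $6/\delta$ windows cover this range with both signs. The total number of windows is at most $12r\,m^{2^r+2}\le m^{2^r+3}$. ∎

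### B. Proof of Proposition 2

The root fits inside $S$, because
$$N_0=2m^{2d+2}(4m^{\gamma+1})^T\le m^{(\gamma+2)T+2d+3}=m^{1/(2\theta)}\le(2N^\theta)^{1/(2\theta)}\le N.$$

At a node of depth $s$, each segment has $2BN_{s+1}\ge2K$ points, so the markers exist. The nets exist by (G3). A node and its ancestors have at most $Tm^4$ net points in total. Therefore $|\Gamma^+|\le(Tm^4+1)^d\le m^{4d+1}$.

For each $x\in\Gamma^+$, take the windows from Proposition 1. Each is described by the signs of the two forms $x-\lambda z_a$ and $x-(1+\delta)\lambda z_a$. Altogether there are at most $2m^{2^r+4d+4}$ such forms. By (G2), they take at most $m^\gamma=B$ sign patterns.

Divide a block according to these patterns, and cut each part into pieces of exactly $N_{s+1}$ points. Fewer than $BN_{s+1}$ points are left over, so there are at least $B$ pieces. A piece has more than $d$ points. By Assumption 1, each $x\in\Gamma^+$ is nonzero at one of them. That point lies in a window of $x$, and hence so does the entire piece. Any $B$ of the pieces can serve as children.

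A leaf has $2qK$ points, so (G4) provides more than $q$ classes. A block at depth $s$ therefore contains $q_s=B(mB)^{T-s-1}q$ clusters. Its size is $2B(4mB)^{T-s-1}\cdot2qK$, which gives $q_sK/|I_i|=4^{-(T-s)}$. ∎

### C. Proofs of Lemmas 1 and 2

*Proof of Lemma 1.* Delete the rows with $\xi_i=0$ and the columns with $\eta_j=0$, and rescale so that $\xi$ and $\eta$ are all-ones vectors. Among the columns of $U$, choose a basis of the column space with maximum volume. By Cramer's rule, every column has coefficients in $[-1,1]$ in this basis. Adding zero terms if necessary, we obtain
$$U_{ij}=\sum_{k=1}^ra_{ik}b_{jk},\qquad|a_{ik}|\le1,\quad|b_{jk}|\le1.$$
The conclusion follows from
$$r+U_{ij}=\frac12\sum_{k=1}^r\bigl\{(1+a_{ik})(1+b_{jk})+(1-a_{ik})(1-b_{jk})\bigr\}.$$
∎

*Proof of Lemma 2.* The ratio $R$ is nondecreasing along $S$, and $u_j$ lies between $w_j$ and $w_{j+1}$. By (2), the sequence $\beta_j$ is nonincreasing and the sequence $\beta_jR(w_j)$ is nondecreasing.

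If $i>j$, then $\beta_iR(w_i)\ge\beta_{j+1}R(w_{j+1})=\beta_jR(u_j)$. Hence
$$\alpha_jf(w_j)\le\beta_jD_a\le\frac{\beta_iR(w_i)D_a}{R(u_j)}=\alpha_i\varphi_i(w_i).$$
If $i<j$, then $\beta_jR(w_j)=\beta_{j-1}R(u_{j-1})\le\beta_iR(u_{j-1})$. Hence
$$\alpha_jf(w_j)\le\beta_jR(w_j)D_b\le\beta_iR(u_{j-1})D_b=\alpha_i\varphi_i(w_i).$$
∎

### D. Proof of Lemma 3

Let $I_j$ be the block of $G_s$ containing $G_{s+1}$. Since the test fails, there are $i\ne j$ and $y\in Y_i$ with $f(y)<m\varphi_i(y)$. If $a=b$, then $\varphi_i=D_az_a$, and (7) is immediate.

Suppose $a<b$, and fix $a\le e\le b$ and $v\in G_{s+1}$. Write $\omega=2^{-K}\le m^{-2}$, and let $[\,\cdot\,]$ denote an indicator. Note that $[e>a]+[e<b]\ge1$.

*Case $i<j$.* Take $c=a$ and $u=u_{j-1}$. The ratio $z_e/z_a$ is nondecreasing and $y$ precedes $v$, which gives the first inequality in (7). All points of $I_j$ lie at least $K$ places after $u$. Therefore
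$$D_b\le D_e\max_C\frac{z_e}{z_b}\le\omega^{[e<b]}D_e\frac{z_e(u)}{z_b(u)},\qquad\frac{z_e(u)}{z_a(u)}\le\omega^{[e>a]}\frac{z_e(v)}{z_a(v)}.$$
Consequently,
$$\frac{f(y)}{z_a(y)}<mD_b\frac{z_b(u)}{z_a(u)}\le m\omega D_e\frac{z_e(v)}{z_a(v)}.$$

*Case $i>j$.* Take $c=b$ and $u=u_j$. The ratio $z_e/z_b$ is nonincreasing and $y$ follows $v$, which gives the first inequality in (7). All points of $I_j$ lie at least $K$ places before $u$. Therefore
$$D_a\le\omega^{[e>a]}D_e\frac{z_e(u)}{z_a(u)},\qquad\frac{z_e(u)}{z_b(u)}\le\omega^{[e<b]}\frac{z_e(v)}{z_b(v)}.$$
Consequently,
$$\frac{f(y)}{z_b(y)}<mD_a\frac{z_a(u)}{z_b(u)}\le m\omega D_e\frac{z_e(v)}{z_b(v)}.$$

In both cases, $m\omega\le m^{-1}$ gives the second inequality in (7). ∎

### E. Proof of Theorem 1

Suppose $(f,C)$ fails every test. Let $G_0\supset\cdots\supset G_T\supset C$ be the path to $C$, and write $\Gamma_s=\Gamma(G_s)$. The sets $\Gamma_s$ increase with $s$. A form in $\Gamma_s$ has the same class on $G_s$, on all later nodes of the path, and on $C$.

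*Part 1: the elimination.* We perform stages $p=0,\ldots,d$. At the start of stage $p$, we have points $y_1,\ldots,y_p$, forms $t_1,\ldots,t_p$, and a set $\mathcal T_p\subset\{0,\ldots,T-1\}$ of consecutive depths. Let $W_p$ be the space of forms vanishing at $y_1,\ldots,y_p$. We maintain three properties:

- $\dim W_p=r-p$, and $f-t_1-\cdots-t_p\in W_p$;
- $|\mathcal T_p|\ge(2r)^{r-p}$;
- each $y_k$ is a net point of some $G_s$ with $s<\min\mathcal T_p$.

They hold initially with $\mathcal T_0=\{0,\ldots,T-1\}$.

By Step 2, the set $W_p\cap\Gamma_s$ is nonempty for every $s\in\mathcal T_p$. Consider the smallest integer interval containing the classes of its members. This interval grows with $s$ inside $\{1,\ldots,\kappa\}$, so it takes at most $r$ values. It is therefore constant on a set $\mathcal T_p'\subset\mathcal T_p$ of at least $|\mathcal T_p|/r$ consecutive depths. Denote its value there by $H_p=[a_p,b_p]$, and put $s_p=\min\mathcal T_p'$.

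Apply Lemma 3 to the failed test $(s_p,a_p,b_p)$. It gives a net point $y_{p+1}$ of $G_{s_p}$ and an index $c_p\in\{a_p,b_p\}$. Since $c_p$ is an endpoint of $H_p$, some $x_p\in W_p\cap\Gamma_{s_p}$ has class $c_p$. This form has no zero on $G_{s_p}$, so we may define
$$t_{p+1}=\frac{(f-t_1-\cdots-t_p)(y_{p+1})}{x_p(y_{p+1})}\,x_p. \tag{8}$$
Then $\dim W_{p+1}=\dim W_p-1$ and $f-t_1-\cdots-t_{p+1}\in W_{p+1}$.

Set $\mathcal T_{p+1}=\mathcal T_p'\setminus\{s_p\}$. Since $|\mathcal T_p|\ge2r$, this set has at least $|\mathcal T_p|/r-1\ge|\mathcal T_p|/(2r)$ elements. All three properties are preserved. After the last stage $W_r=\{0\}$, and so
$$f=t_1+\cdots+t_r.$$

Because $W_{p+1}\subset W_p$ and $\mathcal T_{p+1}\subset\mathcal T_p'$, the intervals are nested:
$$H_0\supset H_1\supset\cdots\supset H_d.$$
The space $W_d$ is one-dimensional, and proportional forms have the same class. Thus $H_d=\{e\}$ for a single index $e$, which belongs to every $H_p$. Put $E=D_ez_e$.

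*Part 2: the size of the terms.* Let $\lambda_p=m^{-1}$ if $a_p<b_p$, and let $\lambda_p=m$ otherwise. By nesting, this sequence is nondecreasing. Define
$$\mu_{p+1}=\max_{G_{s_p+1}}\frac{|t_{p+1}|}{E}.$$

Fix $p$, write $y=y_{p+1}$ and $c=c_p$, and let $v\in G_{s_p+1}$. Both $y$ and $v$ lie in $G_{s_p}$, where $x_p$ has class $c$. Hence
$$\left|\frac{x_p(v)}{x_p(y)}\right|\le2\,\frac{z_c(v)}{z_c(y)}.$$
For $k\le p$, we have $y\in G_{s_p}\subset G_{s_{k-1}+1}$, and therefore $|t_k(y)|\le\mu_kE(y)$. Also $f(y)\ge0$. Using (8) and both inequalities in (7), we find
$$|t_{p+1}(v)|\le2\Bigl\{f(y)+\sum_{k\le p}\mu_kE(y)\Bigr\}\frac{z_c(v)}{z_c(y)}\le2\Bigl(\lambda_p+\sum_{k\le p}\mu_k\Bigr)E(v).$$
By induction,
$$\mu_1+\cdots+\mu_{p+1}\le(3^{p+1}-1)\lambda_p. \tag{9}$$

*Part 3: the oscillation on $C$.* The stages with $a_p<b_p$ come first. By (9), the sum of their terms is at most $3^rE/m$ in absolute value on $C$. They contribute at most $2\cdot3^r/m$ to the oscillation of $f/E$ on $C$.

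At each remaining stage, $x_p$ has class $e$. The oscillation of $t_{p+1}/E$ on $C$ is then at most $\delta\mu_{p+1}$. By (9), these stages contribute at most $3^rm\delta=3^r/m$ in total.

The oscillation of $f/E$ on $C$ is thus at most $3^{r+1}/m\le1/r$. Its maximum is $1$, by the definition of $D_e$. This is (3), so $C$ is flat for $f$. ∎

### F. Proof of Lemma 4

Suppose $(f,C)$ passes $(s,a,b)$, with $C\subset I_j$, and fix $i\ne j$. By the net property, $f-m\varphi_i$ is negative at fewer than $m^{-2}|I_i|$ points of $I_i$. By Proposition 2, it is negative throughout at most $4^Tm^{-2}q_s$ clusters in $I_i$.

Now apply the consequence of (G4) to the two forms $f$ and $f-m\varphi_i$, in each leaf inside $I_i$. Since $f\ge0$ on all points, every other cluster is safe, with at most $\mathcal O(q^{1-1/d})=\mathcal O(q/m^2)$ exceptions per leaf. The fraction of unsafe clusters in $I_i$ is therefore $\mathcal O(m^{-2})$.

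To form a random round, order the clusters of every block uniformly and independently. At each node, form teams from the clusters that occupy the same position in their blocks. The teammate of $C$ in $I_i$ is then uniformly distributed. The probability that $C$ has an unsafe teammate is $\mathcal O(1/m)\le1/2$.

With $L$ independent rounds, the probability that every round gives $C$ an unsafe teammate is at most $2^{-L}$. There are at most $N_0^{d+1}Tr^2=m^{\mathcal O(1)}$ choices of $(f,C,s,a,b)$. A union bound proves the lemma for some $L=\mathcal O(\log m)$. ∎

### G. Proof of Theorem 2

By Theorem 1 and Lemma 4, the construction in Section 3.3 is well defined. Let $\Lambda\le Tr^2L$ be the number of possible labels. Since $L=\mathcal O(\log m)$, we have $r\Lambda\le m$.

*Nonnegativity.* Each thread term is nonnegative and has rank at most one.

In a correction block, the matrix with entries $(\alpha_j/\alpha_i)f(w_j)$ has rank at most $r$, because the weights do not depend on $f$. By (4), the matrix with entries $\varphi_i(w_i)$ is a positive function of $f$ times a positive function of $w_i$. Lemmas 1 and 2 show that the block (5) has nonnegative rank at most $2r$.

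In a flat block, the matrix with entries $f(v)-D_ez_e(v)$ has rank at most $r$, because its rows are forms. By (3), it is bounded in absolute value by the rank-one matrix $D_ez_e(v)/r$. Lemma 1 again gives nonnegative rank at most $2r$.

For the anchor terms, the number $k$ of ceilings in (6) is at most $\Lambda$, and
$$f^C=\Bigl(1-\frac{rk}m\Bigr)f+\frac rm\sum_{i=1}^k(f-m\psi_i).$$
All coefficients are nonnegative. The form $f$ is nonnegative at the anchors of $C$, and so is each $f-m\psi_i$, by safety. Hence the anchor terms are nonnegative.

*Exactness.* Fix a row $f$ and a column $v$ in a cluster $C$.

If $C$ is anchored, each ceiling $\psi_i$ in (6) corresponds to one thread term and one correction block. By (5), these two entries add up to $r\psi_i(v)$. By (1), the anchor terms add up to $f^C(v)$. No other term contributes, so the total is $f(v)$.

If $C$ is not anchored, it is never safe. It therefore receives no contribution from a label that $f$ gives to another cluster. If $C$ is flat, its flat block contributes $f(v)$. Otherwise, the thread term through $v$ for the label of $C$ contributes $f(v)$. In both cases this is the only contribution.

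*Counting.* Let $Q$ be the number of clusters, so that $|S'|=KQ=m^2Q$. For each label, there are $Q/m$ teams and $KQ/m=mQ$ threads. The four families together use at most
$$\Lambda mQ+2r\Lambda mQ+2r^2Q+\mathcal O(Q)=\mathcal O\Bigl(\frac{|S'|\log m}m\Bigr)$$
rank-one terms. Hence
$$\operatorname{rank}_+M(F_0,S')\le|S'|\,m^{-1/2}\le|S'|\,n^{-\theta^r/2}.$$

Finally, $\operatorname{conv}(G_0)$ is full-dimensional. By (N2), every form that is nonnegative on $V$ is a nonnegative combination of the rows in $F_0$. The same bound therefore holds for $M(F,S')$. ∎

### H. Proof of Theorem 3

First let $V$ consist of $n\ge n_0(d)^2$ points with no $d+1$ on a hyperplane. Let $F$ be a finite family of forms that are nonnegative on $V$. While more than $\sqrt n$ points remain, apply Theorem 2 to the remaining points and remove the resulting set $S'$. Each removed set costs at most
$$|S'|(\sqrt n)^{-\theta^r/2}=|S'|\,n^{-c_d}$$
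rank-one terms. The final points cost one term each. Thus
$$\operatorname{rank}_+M(F,V)\le n^{1-c_d}+\sqrt n\le2n^{1-c_d}. \tag{10}$$

For an arbitrary list of $n$ points, perturb the points slightly into general position. Add a small constant to each form to keep it nonnegative on them. The resulting matrices converge to the original one as the perturbation vanishes. By (N3), inequality (10) holds without any assumption on position. Smaller values of $n$ are covered by the trivial bound and a suitable choice of $A_d$.

Now let $M$ be a nonnegative matrix of rank at most $d+1$ with $n$ columns. Delete its zero columns and scale the others to have sum one. They then lie in an affine space of dimension at most $d$, on which every coordinate is an affine function. The scaled matrix is therefore $M(F,V)$ for a list $V$ of at most $n$ points in $\mathbb R^d$. This proves the first statement for columns, and transposition proves it for rows.

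The slack matrix of a $d$-dimensional polytope has rank $d+1$, with one row per facet and one column per vertex. The second statement now follows from (N1). ∎

## References

Beasley, L. B. and Laffey, T. J. (2009) Real rank versus nonnegative rank. *Linear Algebra and its Applications*, **431**, 2330–2335.

Bogomolov, Y., Fiorini, S., Maksimenko, A. and Pashkovich, K. (2015) Small extended formulations for cyclic polytopes. *Discrete & Computational Geometry*, **53**, 809–816.

Bukh, B., Loh, P.-S. and Nivasch, G. (2017) Classifying unavoidable Tverberg partitions. *Journal of Computational Geometry*, **8**, 174–205.

Cohen, J. E. and Rothblum, U. G. (1993) Nonnegative ranks, decompositions, and factorizations of nonnegative matrices. *Linear Algebra and its Applications*, **190**, 149–168.

Erdős, P. and Szekeres, G. (1935) A combinatorial problem in geometry. *Compositio Mathematica*, **2**, 463–470.

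Fiorini, S., Rothvoß, T. and Tiwary, H. R. (2012) Extended formulations for polygons. *Discrete & Computational Geometry*, **48**, 658–668.

Haussler, D. and Welzl, E. (1987) $\varepsilon$-nets and simplex range queries. *Discrete & Computational Geometry*, **2**, 127–151.

He, J., Ma, G., Kang, J. and Yang, Y. (2024) Scalable Bayesian inference for heat kernel Gaussian processes on manifolds. *Preprint arXiv:2405.13342*.

Kwan, M., Sauermann, L. and Zhao, Y. (2022) Extension complexity of low-dimensional polytopes. *Transactions of the American Mathematical Society*, **375**, 4209–4250.

Liu, W., He, J. and Chang, S.-F. (2010) Large graph construction for scalable semi-supervised learning. In *Proceedings of the 27th International Conference on Machine Learning*, 679–686.

Matoušek, J. (1992) Efficient partition trees. *Discrete & Computational Geometry*, **8**, 315–334.

Padrol, A. and Pfeifle, J. (2015) Polygons as sections of higher-dimensional polytopes. *Electronic Journal of Combinatorics*, **22**, P1.24.

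Shitov, Y. (2014a) An upper bound for nonnegative rank. *Journal of Combinatorial Theory, Series A*, **122**, 126–132.

Shitov, Y. (2014b) Sublinear extensions of polygons. *Preprint arXiv:1412.0728*, revised version.

Yannakakis, M. (1991) Expressing combinatorial optimization problems by linear programs. *Journal of Computer and System Sciences*, **43**, 441–466.
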